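\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\e{\varepsilon}
\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\fn{{\mathfrak n}}
\def\hM{{\widehat M}}
\def\oH{{\overline H}}
\def\nh{\nabla_{\!h}}
\def\wt#1{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\title{The optimal rate of nonconvex homogenization on nilpotent covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rate of homogenization of coercive, locally Lipschitz Hamiltonians, with no convexity assumption, on nilpotent covers of compact manifolds. For covers of class $r$ the error is $O(\e^{1/\kappa})$, where $\kappa=\max\{r,\,3+\sum_{j<r}1/j\}$. For stratified groups one can take $\kappa=3+\sum_{j<r}1/j$. Both rates are attained for every $r$.
\end{abstract}

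\maketitle

\section{Introduction}

Contreras, Iturriaga and Siconolfi \cite{CIS} carried the homogenization theorem of Lions, Papanicolaou and Varadhan \cite{LPV} from the torus to any compact manifold $M$. They lift a Tonelli Hamiltonian $H$ to an abelian cover $\pi:\hM\to M$ and prove that the solutions of
\begin{equation}\label{micro}
\partial_tv^\e+H(x,\tfrac1\e\partial_xv^\e)=0,\qquad v^\e(\cdot,0)=f_\e,
\end{equation}
converge to the solution of an effective equation on a vector space. In this paper we drop the convexity of $H$, allow nilpotent covers, and find the optimal rate of convergence.

On the torus, Capuzzo-Dolcetta and Ishii \cite{CDI} obtained the rate $O(\e^{1/3})$ without convexity. For convex $H$, Tran and Yu \cite{TY} proved the optimal rate $O(\e)$, after \cite{MTY} and using an idea of Burago \cite{Bu}. Sorrentino \cite{So} extended \cite{CIS} to nilpotent covers, for Tonelli Hamiltonians and without a rate. His limit space, which is also ours, is Pansu's asymptotic cone \cite{Pa}. Periodic equations on the Heisenberg group and on Carnot groups were homogenized in \cite{BW,Str}. Rates of convergence of distances in Pansu's theorem are given in \cite{BL,LNT}.

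Let $M$ be a compact connected Riemannian manifold without boundary. We call a continuous function $H:T^*M\to\re$ \emph{admissible} if it is
\begin{enumerate}
\item[(a)] \emph{coercive:} $H(x,P)\to+\infty$ as $|P|\to\infty$, uniformly in $x$;
\item[(b)] \emph{locally Lipschitz in $P$}, uniformly in $x$.
\end{enumerate}
We use the same letter for an object on $M$ and for its lift.

Let $\hM$ be a connected regular cover whose deck group $\Gamma$ is torsion-free and nilpotent of class $r\ge1$. By Gromov's theorem \cite{Gr}, every infinite regular cover of polynomial growth has this form once $M$ is replaced by a finite cover. The group $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group $N$, which we identify with its Lie algebra $\fn$. Let $\fn=\fn_1\supset\fn_2\supset\cdots$ be the lower central series. Choose subspaces $V_j$ with $\fn_j=V_j\oplus\fn_{j+1}$ and a Euclidean norm making them orthogonal, and write $g=g_1+\dots+g_r$ accordingly. Let $m\ge1$ be an integer such that
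\begin{equation}\label{defect}
[V_i,V_j]\subset V_{i+j}\oplus\fn_{i+j+m}\qquad\text{for all }i,j.
\end{equation}
One can always take $m=1$. If the splitting is a \emph{stratification}, that is $[V_i,V_j]\subset V_{i+j}$, one can take $m=r$. Parameters of this kind appear in \cite{Co,LNT}.

Set $\delta_\e g=\sum\e^jg_j$. The brackets $[g,g']_\e=\delta_\e[\delta_\e^{-1}g,\delta_\e^{-1}g']$ converge as $\e\to0$, and the limit bracket turns $\fn$ into a Carnot group $G$, with identity $0$. We give $G$ its left-invariant Carnot--Carath\'eodory distance $d_G$. The horizontal differential $\nh u\in V_1^*$ consists of the derivatives along the left-invariant fields in $V_1$.

Since $N$ is contractible, there is a smooth $\Gamma$-equivariant map $F:\hM\to N$. It is proper. We compare $\hM$ with $G$ through
$$F_\e=\delta_\e\circ F .$$
The $\fn$-valued form $\Omega=F^{-1}dF$ descends to $M$, and $\Omega_1$ is closed. For $p\in V_1^*$ put $\omega_p=p\cdot\Omega_1$. The \emph{effective Hamiltonian} $\oH(p)$ is the unique constant for which
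\begin{equation}\label{cell}
H(x,\omega_p+d\chi_p)=\oH(p)
\end{equation}
has a viscosity solution $\chi_p$ on $M$. For an abelian cover and a Tonelli Hamiltonian, $F_\e$ is the map of \cite{CIS} and $\oH$ is Mather's alpha function. The limit problem is
\begin{equation}\label{macro}
\partial_tu+\oH(\nh u)=0\quad\text{in }G\times]0,\infty[,\qquad u(\cdot,0)=f .
\end{equation}
Finally, write
$$
\wt g=\Big(1+\sum_j|g_j|^{2r!/j}\Big)^{1/(2r!)},\qquad
h_r=\sum_{j=1}^{r-1}\frac1j,\qquad
\kappa=\max\Big\{3+h_r,\ \frac rm\Big\}.
$$
The weight $\wt g$ is smooth and comparable to $1+d_G(0,g)$.

\begin{Theorem}\label{TA}
Let $H$ be admissible and let $f:G\to\re$ be Lipschitz. Then \eqref{macro} has a unique Lipschitz viscosity solution $u$.

Given $A,R,T>0$ there are $C,R'>0$ with the following property. Let $0<\e\le1$, let $f_\e:\hM\to\re$ be uniformly continuous with $|f_\e|\le A\wt{F_\e}$, and let $v^\e$ be the viscosity solution of \eqref{micro}. Then
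$$
|v^\e(x,t)-u(F_\e(x),t)|\le C\,\e^{1/\kappa}+\sup_{\wt{F_\e}\le R'}|f_\e-f\circ F_\e|
$$
whenever $\wt{F_\e(x)}\le R$ and $0\le t\le T$.
\end{Theorem}

The first values of the exponent $1/\kappa$ are
$$
\begin{array}{c|ccccccc}
r&1&2&3&4&5&6&7\\ \hline
\text{all groups}&1/3&1/4&2/9&6/29&12/61&1/6&1/7\\
\text{stratified groups}&1/3&1/4&2/9&6/29&12/61&60/317&20/109
\end{array}
$$

\subsection{Optimality}
None of these exponents can be improved.

\begin{Theorem}\label{TB}
For all $r,m\ge1$ there are a cover of class $r$ satisfying \eqref{defect}, an admissible locally Lipschitz $H$, a Lipschitz $f$, a point $x_0$ with $F(x_0)=0$ and $c>0$ such that, for $f_\e=f\circ F_\e$ and all small $\e$,
$$|v^\e(x_0,1)-u(0,1)|\ge c\,\e^{1/\kappa}.$$
\end{Theorem}

The number $3+h_r$ is not caused by a lack of differentiability. It persists for Hamiltonians that satisfy all the Tonelli conditions except convexity.

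\begin{Theorem}\label{TC}
Let $r,k\ge2$ and $0<\kappa'<3+h_r$. Let $\Gamma$ be a lattice in the group of unipotent upper triangular real matrices of size $r+1$, with its standard stratification. There are a cover with deck group $\Gamma$, a superlinear $H$ of class $C^k$, a Lipschitz $f$ and a point $x_0$ with $F(x_0)=0$ such that, for $f_\e=f\circ F_\e$ and all small $\e$,
$$v^\e(x_0,1)-u(0,1)\ge\e^{1/\kappa'}.$$
\end{Theorem}

We add three comments.

1) On the torus Theorem \ref{TA} is the estimate of \cite{CDI}, so its interest lies in the case $r\ge2$. The proof uses doubling of variables and Evans' perturbed test function \cite{Ev}. The new ingredient is a penalization with a different length scale on each layer $V_j$. It makes left and right derivatives nearly agree, and the harmonic sum comes from the ratios of consecutive scales.

2) Theorem \ref{TB} concerns the worst cover of a given class. In class two we also show that $1/4$ is the optimal exponent for each individual deck group (\S\ref{two}). We do not determine the exponent of each group of higher class, nor the exponent for $C^\infty$ Hamiltonians.

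3) The choice $f_\e=f\circ F_\e$ is allowed in Theorem \ref{TA} if $f$ has compact support or if the splitting is a stratification. In general one first cuts off $f$ outside a ball whose radius tends to infinity. In either case the last term of the estimate vanishes for small $\e$.

\section{The rescaled covers}\label{spaces}

From now on products of elements of $\fn$ are taken in $G$ unless otherwise stated. In the group defined by $[\,,]_\e$, the differential at $0$ of the left translation by $g$ is
$$J_\e(g)\xi=\xi+\tfrac12[g,\xi]_\e+\cdots,$$
a universal polynomial in $[g,\cdot]_\e$. That of the right translation is $J_\e(-g)$. Since $\delta_\e$ is an isomorphism from $N$ to this group, $dF_\e=J_\e(F_\e)\,\delta_\e\Omega$.

For $0\le\e\le1$ the $V_j$-component of $J_\e(g)\xi$ is at most $C\wt g^{j-1}|\xi|$, while $|\partial_{g_j}\wt g|\le C\wt g^{1-j}$. Hence
\begin{equation}\label{weight}
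|\nh\wt\cdot|\le C,\qquad |\tfrac1\e\,d\wt{F_\e}|\le C .
\end{equation}
By \eqref{defect}, $J_\e=J_0+O(\e^m)$ on compact sets. So for $y\in G$ the map $g(x)=y^{-1}F_\e(x)$ satisfies
\begin{equation}\label{dg}
\tfrac1\e\,dg_1=\Omega_1,\qquad
\tfrac1\e\,dg=J_0(g)\sum_l\e^{l-1}\Omega_l+O(\e^m),
\end{equation}
as long as $y$ and $g$ stay bounded.

Given $0<\eta\le1$, define scales by
$$b_r=\eta,\qquad b_{j-1}=\eta^{1/(j-1)}\,b_j,\qquad a_j=b_j^{\,j}.$$
Then
\begin{equation}\label{scales}
\eta^{1+h_r}=b_1\le\dots\le b_r,\qquad
\frac{b_j\,a_{j-1}}{a_j}=\eta,\qquad a_1\ge\dots\ge a_r=\eta^r .
\end{equation}
In this section and the next we take $\eta=\e^{1/\kappa}$, so that
\begin{equation}\label{eta}
\e\le\eta^2b_1\le\eta^3,\qquad \e^m\le\eta^r .
\end{equation}
The penalization is
$$\psi(g)=\sum_{j=1}^r b_j\,\frac{|g_j|^2}{a_j^2}.$$
Put $\|g\|_j=\max_{i\le j}|g_i|^{1/i}$. By homogeneity, $\|g\|_r$ is comparable to $d_G(0,g)$.

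\begin{Lemma}\label{box}
Let $w:G\to\re$ be $\ell$-Lipschitz and $z\in G$. Suppose that $y$ minimizes $w(y)+\psi(y^{-1}z)$, and let $g=y^{-1}z$. Then $\|g\|_j\le Cb_j$ for all $j$, where $C$ depends only on $G$ and $\ell$.
\end{Lemma}

\begin{proof}
We use downward induction. Fix $j$ and assume the bound for all larger indices. Write $g=g'+g''$ with $g'=g_1+\dots+g_j$, and
$$(g')^{-1}g=g''+E .$$
The component $E_i$ is a polynomial in $g$, homogeneous of degree $i$ for the dilations. It vanishes when $g'=0$ and when $g''=0$, so each of its monomials contains a coordinate of $g'$ and a coordinate of $g''$. Thus $E_i=0$ for $i\le j+1$. For $i\ge j+2$ only layers below $i$ occur in $E_i$, and
$$|E_i|\le C\|g\|_j\,\|g\|_{i-1}^{i-1}\le C\|g\|_j\,a_{i-1}.$$
By \eqref{scales} and the induction hypothesis, $|E_i|/a_i\le C\eta\|g\|_j/b_i\le C$ and $|g_i|/a_i\le C$ for $i>j$. Therefore
$$\psi(g''+E)\le\psi(g'')+C\eta\|g\|_j .$$
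Comparison of $y$ with $yg'$ gives $\psi(g)\le\psi(g''+E)+C\|g\|_j$. Since $\psi(g)=\psi(g')+\psi(g'')$, we obtain $\psi(g')\le C\|g\|_j$.

Choose $l\le j$ with $|g_l|=\|g\|_j^l$. Then $b_l(\|g\|_j/b_l)^{2l}\le C\|g\|_j$, whence $\|g\|_j\le Cb_l\le Cb_j$.
\end{proof}

At such a point the two sides of the penalization see the same momentum up to $O(\eta)$. This remains true on a large ball of $\hM$.

\begin{Lemma}\label{match}
Let $B>0$, $y_0\in G$, $x_0\in\hM$ and $g(x)=y_0^{-1}F_\e(x)$. Suppose that $\wt{y_0}\le B$ and $\|g(x_0)\|_j\le Bb_j$ for all $j$. Let $p\in V_1^*$ be the scalar product with $2g_1(x_0)/b_1$. Then $|p|\le2B$ and, for $\e$ small,
\begin{enumerate}
\item[(i)] the horizontal differential of $y\mapsto-\psi(y^{-1}F_\e(x_0))$ at $y_0$ is $p+O(\eta)$;
\item[(ii)] $\frac1\e\,d(\psi\circ g)=\omega_p+O(\eta)$ on the ball of center $x_0$ and radius $B/\eta$.
\end{enumerate}
The constants depend only on $B$ and on the geometric data.
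\end{Lemma}

\begin{proof}
Consider the region $\mathcal R=\{g:\|g\|_j\le(B+1)b_j\text{ for all }j\}$. There $|\partial_{g_j}\psi|\le Cb_j/a_j$. Moreover, for $\xi\in V_l$ and $j\ge2$, the $V_j$-component of $J_0(\pm g)\xi$ vanishes if $l>j$ and is at most $Cb_{j-1}^{\,j-l}|\xi|$ otherwise.

The derivative in (i) along a unit vector $\xi\in V_1$ is $d\psi(g)J_0(-g)\xi$. The first layer contributes $p\cdot\xi$. Each layer $j\ge2$ contributes $O(b_ja_{j-1}/a_j)=O(\eta)$.

For (ii), while $g(x)\in\mathcal R$ we have, by \eqref{dg}--\eqref{eta},
\begin{equation}\label{dgj}
|\tfrac1\e\,dg_j|\le C\sum_{l\le j}\e^{l-1}b_{j-1}^{\,j-l}+C\e^m\le Ca_{j-1},\qquad j\ge2 .
\end{equation}
Follow a path from $x_0$ of length at most $B/\eta$. Until $g$ leaves $\mathcal R$, the component $g_1$ changes by at most $C\e/\eta\le C\eta b_1$. For $j\ge2$, $g_j$ changes by at most $C\e a_{j-1}/\eta=C\e a_j/b_j\le C\eta^2a_j$. So for small $\e$ the map $g$ never leaves $\mathcal R$. In $\frac1\e d(\psi\circ g)$ the first layer contributes $(2g_1/b_1)\cdot\Omega_1=\omega_p+O(\eta)$, and the others contribute $O(\eta)$ by \eqref{dgj}.
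\end{proof}

\section{Homogenization in nilpotent covers}

We use the following standard facts on viscosity solutions \cite{Ba,Ev,LPV}. The usual proofs apply in charts.

Let a continuous coercive Hamiltonian be invariant under a cocompact group of isometries. For uniformly continuous data the Cauchy problem has a unique solution that is uniformly continuous on bounded time intervals. The comparison principle holds in this class, and the solution is Lipschitz if the datum is. The viscosity inequalities also hold at an extremum relative to $\{t\le T\}$ attained at time $T$.

If $H$ is admissible, then $\oH$ is locally Lipschitz. The solutions $\chi_p$ of \eqref{cell}, normalized to vanish at one point, are uniformly bounded and uniformly Lipschitz for $p$ in a bounded set.

The function $\oH$ is coercive. Indeed, an upper bound on $\oH(p)$ bounds $\omega_p+d\chi_p$, hence the periods of $\omega_p$, and the periods of $\Omega_1$ span $V_1$.

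The next lemma is the perturbed test function argument of \cite{Ev}.

\begin{Lemma}\label{test}
Let $|p|\le B$ and let $\phi$ be smooth. Suppose that $v^\e-\e\chi_p-\phi$ has a maximum over $\hM\times[0,T]$ at a point with $t>0$, and that $|\frac1\e\partial_x\phi-\omega_p|\le1$ there. Then at that point
$$\partial_t\phi+\oH(p)\le C\,|\tfrac1\e\partial_x\phi-\omega_p|,$$
with $C$ independent of $\e$, $p$ and $\phi$.
\end{Lemma}

\begin{proof}
We may assume that the maximum is strict. In a chart, maximize
$$v^\e(x,t)-\e\chi_p(x')-\phi(x,t)-\e|x-x'|^2/(2\delta).$$
At the maximum $\xi=(x-x')/\delta$ is a subgradient of $\chi_p$, so it is bounded, and
$$\partial_t\phi+H(x,\tfrac1\e\partial_x\phi+\xi)\le0,\qquad H(x',\omega_p+\xi)\ge\oH(p).$$
Let $\delta\to0$ and use (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
\emph{Existence.} Let $\varphi_\delta$ be the dilates of a smooth compactly supported probability density on $G$, and put $f^\delta(g)=\int f(y)\varphi_\delta(y^{-1}g)\,dy$. Then $|f^\delta-f|\le C\delta$, and the left-invariant derivatives of $f^\delta$ along $V_j$ are $O(\delta^{1-j})$. Using a left-invariant Riemannian metric, solve the coercive equation
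$$\partial_tu^\delta+\oH(\nh u^\delta)+\delta^r|du^\delta|=0,\qquad u^\delta(\cdot,0)=f^\delta .$$
By comparison $|\partial_tu^\delta|\le C$, and then $|\nh u^\delta|\le C$ by the coercivity of $\oH$. A subsequence converges locally uniformly to a Lipschitz solution of \eqref{macro}. From now on $u$ is any such solution.

\smallskip
\emph{Localization.} By \eqref{weight} and comparison, $|v^\e|\le A\wt{F_\e}+Ct$. So there is $A_1$ with $|v^\e|\le A_1\wt{F_\e}$ and $|u|\le A_1\wt\cdot$ for $t\le T$. In particular it suffices to treat small $\e$.

Extend $u$ to $s<0$ by $u(y,s)=f(y)+\Lambda_0s$. For large $\Lambda_0$ this is a supersolution on $G\times\re$, because a test function touching from below at $s\le0$ has time derivative at least $\Lambda_0$. Let $Z$ be smooth, with $0\le Z'\le1$, $Z=0$ on $]-\infty,0]$ and $Z(a)\ge a-1$. Put
$$\tilde u(y,s)=u(y,s)+(2A_1+1)\,Z\big(\wt y-R+\Lambda(s-T)\big).$$
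The Lipschitz constant of $\tilde u$ in $y$ does not depend on $\Lambda$. Since $\oH$ is locally Lipschitz, \eqref{weight} shows that $\tilde u$ is a supersolution for large $\Lambda$. It equals $u$ when $\wt y\le R$ and $s\le T$. For $0\le t\le T$, the difference $v^\e-\tilde u(F_\e,t)$ tends to $-\infty$ at infinity. It is negative where $\wt{F_\e}\ge R'$, for some $R'$ independent of $\e$. Let $D$ be the supremum in the statement, for this $R'$.

Define
\begin{equation}\label{U}
U(z,t)=\min_{(y,s)\in G\times\re}\Big\{\tilde u(y,s)+\psi(y^{-1}z)+\frac{(t-s)^2}\eta\Big\}.
\end{equation}
At a minimizer $|t-s|\le C\eta$, and $d_G(y,z)\le C\eta$ by Lemma \ref{box}. Hence $U$ is continuous and $\tilde u-C_0\eta\le U\le\tilde u$. We claim that, for a large constant $K$,
\begin{equation}\label{claim}
v^\e(x,t)-U(F_\e(x),t)-K\eta t\le D+(C_0+1)\eta\quad\text{on }\hM\times[0,T].
\end{equation}
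This gives the required upper bound for $v^\e$.

\smallskip
\emph{Proof of \eqref{claim}.} The constants below do not depend on $K$. Suppose that \eqref{claim} fails, and let $(x_0,t_0)$ maximize its left side. Then $\wt{F_\e(x_0)}\le R'$. Let $(y_0,s_0)$ be a minimizer in \eqref{U} for $(F_\e(x_0),t_0)$. By Lemma \ref{box} we can apply Lemma \ref{match}, which provides a bounded $p$. Put $q=2(t_0-s_0)/\eta$. Since $\tilde u$ is a supersolution, Lemma \ref{match}(i) gives
\begin{equation}\label{super}
q+\oH(p)\ge-C\eta .
\end{equation}

The function
$$\Phi(x,t)=v^\e(x,t)-\tilde u(y_0,s_0)-\psi(y_0^{-1}F_\e(x))-\frac{(t-s_0)^2}\eta-K\eta t$$
lies below the left side of \eqref{claim} and agrees with it at $(x_0,t_0)$. So it is maximal there, and
$$\Phi(\cdot,0)\le D+C_0\eta<\Phi(x_0,t_0)-\eta .$$
Let $d$ be the distance on $\hM$. Choose a smooth $\vartheta$ with $|\vartheta-d(\cdot,x_0)|\le1$ and $|d\vartheta|\le2$. Let $(x_1,t_1)$ maximize
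$$\Phi-\e\chi_p-\e\eta\vartheta-(t-t_0)^2/\eta .$$
Comparison with the value at $(x_0,t_0)$ gives
$$\big[\Phi(x_0,t_0)-\Phi(x_1,t_1)\big]+\e\eta\,d(x_0,x_1)+(t_1-t_0)^2/\eta\le C\e .$$
As $\e\le\eta^3$, it follows that $t_1>0$, $d(x_0,x_1)\le C/\eta$ and $|t_1-t_0|\le C\eta^2$. Lemma \ref{test} at $(x_1,t_1)$ and Lemma \ref{match}(ii) now give
$$q+K\eta+\oH(p)\le C\eta .$$
This contradicts \eqref{super} if $K$ is large.

\smallskip
\emph{Conclusion.} Once the correctors and the bounds on $u$ and $v^\e$ are available, the argument does not use coercivity. It therefore applies to $-v^\e$ and $-u$, with Hamiltonian $-H(x,-P)$ and correctors $-\chi_{-p}$. This gives the lower bound.

Since $\Gamma$ is cocompact, every point of $G$ is a limit of points $F_\e(x_\e)$. Take $f_\e$ as in comment 3). The estimate identifies any Lipschitz solution $u$ with the limit of $v^\e$, so $u$ is unique. It also shows that $u$ depends monotonically on $f$.
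\end{proof}

\section{Lower bounds}

Theorem \ref{TB} follows from \S\ref{tri} if $\kappa=3+h_r$, and from \S\ref{fil} otherwise.

\subsection{Triangular groups}\label{tri}
Let $N_0$ be the group of unipotent upper triangular matrices with indices $0,\dots,r$. It is stratified, the elementary matrix $E_{ij}$ having degree $j-i$. Let $y_0=1,y_1,\dots,y_r$ be the entries of the first row. On functions of $y=(y_1,\dots,y_r)$ the left-invariant field $E_{ij}$ acts as $y_i\partial_{y_j}$.

Take $N=G=N_0\times\re$, with last coordinate $z$, and let $\Gamma$ be the group of integer points. Let $\hM=N\times\T$, with $s\in\T=\re/\Z$, and let $F$ be the projection. On $\hM$ we write $y,z$ for $y\circ F_\e$, $z\circ F_\e$. In the invariant frame, the momentum $P=\frac1\e dw$ of a function $w(y,z,s)$ has components
$$\e^{j-i-1}y_i\,\partial_{y_j}w\quad(i<j),\qquad q=\partial_zw,\qquad\tfrac1\e\partial_sw .$$
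We call $p_j$ the component of a covector along $E_{j-1,j}$. Here $p_j=y_{j-1}\partial_{y_j}w$.

For small $\eta$ put $b=\eta^{1+h_r}$ and
$$\rho_1=\max\{|y_1|,b\},\qquad\rho_j=\big(\rho_{j-1}^{\,j}+|y_j|\big)^{1/j}.$$
We have $0\le\partial\rho_j/\partial\rho_{j-1}\le1$, hence $|\partial_{y_j}\rho_l|\le\rho_j^{1-j}$. Also $|y_i|\le\rho_j^i$ for $i\le j$. So if $\e\le b$, all components of the momentum of $\rho_l$ are bounded by $1$. Let $\rho_l^0$ be defined in the same way with $b=0$. It is Lipschitz on $G$, and $0\le\rho_l-b\le\rho_l^0\le\rho_r^0$.

\begin{Lemma}\label{chain}
Let $r\ge2$, $|y_1|\ge b/2$ and $\rho_r\le2\eta$. Then for some $j\in\{2,\dots,r\}$,
$$|y_{j-1}|\ge\tfrac12\rho_{j-1}^{\,j-1}\qquad\text{and}\qquad|y_{j-1}|\ge8^{-r}\eta\,\rho_j^{\,j-1}.$$
\end{Lemma}

\begin{proof}
The first inequality holds for $j=2$. If for some $j$ the first holds and the second fails, then $\rho_j\ge4\eta^{-1/(j-1)}\rho_{j-1}$. Hence $|y_j|=\rho_j^j-\rho_{j-1}^j\ge\rho_j^j/2$, which is the first inequality for $j+1$. If the lemma were false, we would get $\rho_r\ge4\eta^{-h_r}b=4\eta$.
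\end{proof}

We take as initial datum
$$f=|z|+(r+3)\rho_r^0 .$$

\begin{Lemma}\label{zero}
If $\oH\ge-\sum_{j\ge2}|p_j|$, then $u(0,1)\le0$.
\end{Lemma}

\begin{proof}
Given $\delta>0$, choose $B$ with $f\le\delta+B(|y|^2+z^2)$, and let
$$\phi=\delta(1+t)+e^{Ct}\big(B(|y|^2+z^2)+\delta\wt\cdot^2\big).$$
For some $C$ independent of $\delta$ and $B$ we have $\partial_t\phi>\sum_{j\ge2}|E_{j-1,j}\phi|$. So the maximum of $u-\phi$ over $G\times[0,1]$ is attained at $t=0$. Thus $u(0,1)\le(2+e^C)\delta$.
\end{proof}

\emph{The Hamiltonian.} Let $\zeta_0\ge0$ be smooth and supported in $]\frac34,\frac32[$, with $\zeta_0(1)=1$. Put
$$\Psi(s,p_1,q)=\sum_{\lambda\in\{1/2,\,1/4,\dots\}}\lambda\,\zeta_0(q/\lambda)\cos^2\!\big(\pi(p_1/\lambda-s)\big).$$
The terms have disjoint supports and uniformly bounded derivatives, so $\Psi$ is Lipschitz. With $K$ to be fixed, the Hamiltonian
$$H=-\Psi(s,p_1,q)-\sum_{j\ge2}|p_j|+r\,(|P|-K)_+$$
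is admissible. Given a horizontal covector $p=(p_1,\dots,p_r,q)$, there is $s_0$ with $\Psi(s_0,p_1,q)=0$. Test \eqref{cell} at a maximum of $\chi_p-\dist(s,s_0)^2/\delta$ and let $\delta\to0$. This gives $\oH(p)\ge-\sum_{j\ge2}|p_j|$, so $u(0,1)\le0$.

\smallskip
\emph{A subsolution.} Define $\eta$ by $\e=b\eta^2=\eta^{3+h_r}$, and choose a dyadic $\lambda\in]\eta/2,\eta]$. Fix a smooth odd function $\tau$ with $0\le\tau'\le1$, equal to the identity on $[-2,2]$ and to $3$ on $[5,\infty[$. Let
$$W(y_1,s)=\max\big\{\xi y_1-b\xi^2/2\ :\ \xi=\tau(\lambda(i+s)),\ i\in\Z\big\}.$$
The maximizing $\xi$ is the one closest to $y_1/b$. If $|y_1|\le3b$ it lies within $\lambda/2$ of $y_1/b$, and otherwise it is $\pm3$. Hence $|\partial_{y_1}W|\le3$ and $|\partial_sW|\le b\lambda^2\le\e$. Moreover $\partial_{y_1}W\in\lambda(\Z+s)$ almost everywhere in $\{|y_1|\le3b/2\}$.

With $c=8^{-r}/r$, put
$$w=\lambda z+W+\sum_{j=2}^r(\rho_j-b)+\max\{c\eta t,\ \rho_r-b\},\qquad0\le t\le1 .$$
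The momentum of $w$ is bounded by a constant depending only on $r$, which we take as $K$. Locally $w$ is a maximum of finitely many smooth functions, so it is semiconvex. It is therefore a viscosity subsolution of \eqref{micro} as soon as the inequality holds almost everywhere.

Where $\rho_r-b>c\eta t$ we have $\partial_tw=0$ and $H\le0$. Where $\rho_r-b<c\eta t$ we have $\partial_tw=c\eta$ and $\rho_r\le b+c\eta$, and there are two cases.
\begin{itemize}
\item Suppose $r=1$ or $|y_1|<b$. Then $p_1=\partial_{y_1}W\in\lambda(\Z+s)$ and $q=\lambda$. So $H\le-\lambda\le-c\eta$.
\item Otherwise take $j$ from Lemma \ref{chain}. All the $\rho_l$ are nondecreasing in $|y_j|$, so $|p_j|\ge|y_{j-1}|\rho_j^{1-j}/j\ge c\eta$. Again $H\le-c\eta$.
\end{itemize}
Thus $w$ is a subsolution, and $w(\cdot,0)\le f\circ F_\e$. At $x_0=(0,0)\in N\times\T$, comparison gives
$$v^\e(x_0,1)-u(0,1)\ge w(x_0,1)=c\,\e^{1/(3+h_r)}.$$

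\subsection{Groups that are not stratified}\label{fil}
Suppose now that $r/m>3+h_r$, so that $n=r-m\ge3$. We use a central product of two filiform algebras, of the kind studied in \cite{LPT}. Let $\fn$ have basis $X,Y_1,\dots,Y_r,X',Y'_1,\dots,Y'_{n-1}$ and nonzero brackets
$$[X,Y_j]=Y_{j+1}\ \ (j<r),\qquad[X',Y'_j]=Y'_{j+1}\ \ (j<n-1),\qquad[X',Y'_{n-1}]=Y_r .$$
Give degree $1$ to $X,X'$ and degree $j$ to $Y_j,Y_j'$. Then \eqref{defect} holds. The structure constants are rational, so $N$ has a lattice. The limit group is a product $G=G_1\times G_2$, where $G_1$ is generated by $X,Y_1$ and $G_2$ by $X',Y_1'$.

Take $\hM=N$, $F=\mathrm{id}$ and the left-invariant Hamiltonian
$$H(P)=|P(X')|+|P(Y_1')|+(|P|-1)_+ .$$
The correctors vanish, so $\oH$ is given by the same formula. The function $f_0(g)=-d_{G_1}(0,\mathrm{pr}_1g)$ is a stationary solution of the limit equation. Let $f\ge f_0$ be Lipschitz, compactly supported and equal to $f_0$ near $0$. By monotonicity, $u(0,1)\ge0$.

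On the other hand, $\partial_tv^\e+\frac1\e\xi v^\e\le0$ in the viscosity sense for $\xi=\pm X',\pm Y_1'$. So $v^\e$ does not increase along the flows of these fields, run at speed $1/\e$. In $N$, the iterated commutator of $\exp(aY_1')$ with $n-1$ copies of $\exp(aX')$ is $\exp(\pm a^nY_r)$. For $a$ a suitable constant times $1/\e$, the corresponding path takes unit time. Therefore
$$v^\e(0,1)\le f\big(\delta_\e(\mp a^nY_r)\big)=f(\mp c'\e^mY_r)=-c\,\e^{m/r}.$$
This completes the proof of Theorem \ref{TB}. \qed

\subsection{Groups of class two}\label{two}
Let $\Gamma$ be any torsion-free finitely generated group of class two. If $\dim V_1=2$, then $N$ is the Heisenberg group, and Theorem \ref{TC} shows that no exponent above $1/4$ is possible.

If $\dim V_1\ge3$, fix a nonzero $\ell\in V_2^*$. Choose linear coordinates $\xi_1,\dots,\xi_{n'}$, $\xi'_1,\dots,\xi'_n$ on $V_1$ in which $\ell([\,,])=\sum_{i\le n}d\xi_i\wedge d\xi_i'$. Then $n'\ge\max\{n,2\}$. The function $y_2=\ell(g_2)+\frac12\sum_{i\le n}\xi_i\xi_i'$ has left-invariant derivative $0$ in each direction $\xi_i$, and $\xi_i$ in the direction $\xi_i'$. Now repeat \S\ref{tri} with these changes:
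\begin{itemize}
\item use $\max_{i\le n}|\xi_i|$ for $|y_1|$ in $\rho_1$, use $\xi_1$ in $W$, and take $z=\xi_2$;
\item replace $|p_2|$ by the largest absolute value of the momenta in the directions $\xi'_i$;
\item take $y=(\xi_1,\dots,\xi_n,y_2)$ in Lemma \ref{zero}.
\end{itemize}
The same verification gives an error of at least $c\,\e^{1/4}$.

\section{Differentiable Hamiltonians}

\begin{proof}[Proof of Theorem \ref{TC}]
We modify \S\ref{tri}, now with $N=N_0$ and without the variable $z$. A Whitney function replaces $\Psi$, and additional circle variables, which record signs, replace the absolute values. Fix an integer $n>k$ with $3+h_r-1/n>\kappa'$. Define $\eta$ by $\e=b\eta^{2-1/n}$, where $b=\eta^{1+h_r}$. Then $\e/b=o(\eta^{3/2})$ and $b=o(\eta)$.

\smallskip
\emph{The Hamiltonian.} By Assouad's theorem \cite{As}, the interval $[-3,3]$ with the distance $|a-a'|^{1/n}$ has a bi-Lipschitz embedding into some $\re^d$. After scaling, we regard its image $E$ as a subset of a small cube in $\T^d$. The inverse map $\mu:E\to[-3,3]$ satisfies $|\mu(s)-\mu(s')|\le C|s-s'|^n$. By Whitney's theorem \cite[Ch.~VI]{St}, it extends to a $C^{n-1,1}$ function on $\T^d$ whose derivatives of orders $1,\dots,n-1$ vanish on $E$. Let $\nu$ be the $n$-th power of a regularized distance to $E$ \cite[Ch.~VI]{St}. Then $\mu,\nu\in C^k$, $\nu\ge0$, $\nu=0$ on $E$, and
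\begin{equation}\label{whit}
|d\mu|+|d\nu|\le C\nu^{1-1/n}.
\end{equation}

For $e\in\{-1,0,1\}$ and $\theta\in\T$ let $D_e(\theta)=\dist(\theta,e/3)^2\le1/4$. Choose a smooth $I:\T\to[-1,1]$ equal to $e$ within distance $1/10$ of $e/3$. Then $-D_e$ is semiconvex, and almost everywhere
\begin{equation}\label{switch}
I(\theta)\ne e\quad\Longrightarrow\quad|D_e'(\theta)|\ge1/5 .
\end{equation}
Take $\hM=N\times\T^d\times\T^{2r}$. The last factor has coordinates $\theta_j,\theta_j'$, $1\le j\le r$, and momentum $\sigma$. Put
$$H=-I(\theta_1)I(\theta_1')\big(\tau(p_1)-\mu(s)\big)-\nu(s)-\sum_{j\ge2}I(\theta_j)I(\theta_j')\,p_j-\Lambda|\sigma|^2+Q(P).$$
Here $Q\ge0$ is smooth, vanishes for $|P|\le K$ and equals $|P|^4$ for large $|P|$. The constants $K$ and $\Lambda$ are chosen below, in this order.

Given $p$, choose $s_0\in E$ with $\mu(s_0)=\tau(p_1)$ and test \eqref{cell} as in \S\ref{tri}. This gives $\oH\ge-\sum_{j\ge2}|p_j|$. So $u(0,1)\le0$ for $f=(r+3)\rho_r^0$, by Lemma \ref{zero}.

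\smallskip
\emph{The pieces of the subsolution.} First, let $\tilde\rho_1=\rho_1$ and
$$\tilde\rho_j=\max_{e_j=\pm1}\Big\{\big(\tilde\rho_{j-1}^{\,j}+e_jy_j\big)_+^{1/j}-\e D_{e_j}(\theta_j)\Big\},\qquad j\ge2 .$$
By induction $\rho_j-j\e\le\tilde\rho_j\le\rho_j$. So for the maximizing sign the root lies between $\rho_j/2$ and $\rho_j$. As before, $\tilde\rho_j$ has bounded momentum, is locally semiconvex, and increases with $\tilde\rho_{j-1}$.

Next, let
$$\alpha_j=y_j\Big(b^{2r!}+\sum_{1\le i\le j}y_i^{2r!/i}\Big)^{-j/(2r!)}.$$
These functions are smooth and bounded, with momenta $O(1/b)$. There is $c_1>0$ such that $|y_j|\ge\rho_j^j/2$ implies $|\alpha_j|\ge c_1$. Let $\zeta:\re\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and to $0$ outside $]-2,2[$. Put
\begin{align*}
S_1&=\e\max_{e_1'\in\{0,1\}}\big\{e_1'\big(\zeta(2y_1/b)-\tfrac12\big)-D_{e_1'}(\theta_1')\big\},\\
S_j&=\e\max_{e_j'\in\{-1,0,1\}}\big\{e_j'\alpha_{j-1}/c_1-\tfrac12|e_j'|-D_{e_j'}(\theta_j')\big\},\qquad j\ge2 .
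\end{align*}
Their momenta along $N$ are $O(\e/b)=o(\eta)$. Since $0\le D_e\le1/4$, the maximizing indices satisfy
\begin{equation}\label{select}
\begin{aligned}
e_1'=1&\ \Rightarrow\ |y_1|<b,&\qquad e_1'=0&\ \Rightarrow\ |y_1|>b/2,\\
e_j'\ne0&\ \Rightarrow\ e_j'y_{j-1}>0,&\qquad e_j'=0&\ \Rightarrow\ |\alpha_{j-1}|<c_1\qquad(j\ge2).
\end{aligned}
\end{equation}

Finally, let $\Delta=\tau(y_1/b)-\mu(s)$ and $A=\big(\Delta^2+(\eta+\nu)^2\big)^{1/4}$, and put
$$W=\int_0^{y_1}\tau(a/b)\,da+\max_{e_1=\pm1}\Big\{e_1\Big(\frac{\e\Delta}A+b\eta^2\zeta(\nu/\eta)\,\tau(\Delta/\eta)\Big)-\e AD_{e_1}(\theta_1)\Big\}.$$
The derivatives of $A$ and of $\Delta/A$ with respect to $\Delta$ and $\nu$ are $O(1/A)$, and $A^2\ge\eta+\nu$. With \eqref{whit} this gives $|\partial_sW|\le C\e+Cb\eta^{2-1/n}\le C\e$. The other components of the momentum of $W$ are bounded too. For $|y_1|<b$, since $\e/(bA)=o(\eta)$,
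$$\partial_{y_1}W-\mu=\Delta+e_1\eta\,\zeta(\nu/\eta)\,\tau'(\Delta/\eta)+o(\eta).$$
If the maximizing sign has $e_1\Delta<0$, then $\e|\Delta|/A\le\e A/8$. So in all cases $e_1\Delta\ge|\Delta|-A^2/4$. Also
$$|\Delta|+\nu+\eta\,\zeta(\nu/\eta)\,\tau'(\Delta/\eta)\ge\max\{\eta,|\Delta|+\nu\}\ge A^2/2 .$$
Consequently, if $|y_1|<b$ and $p_1=\partial_{y_1}W+o(\eta)$, then for small $\e$
\begin{equation}\label{gain}
\tau(p_1)=p_1,\qquad e_1(p_1-\mu)+\nu\ge\eta/5,\qquad|p_1-\mu|\le3A^2 .
\end{equation}

\smallskip
\emph{Verification.} With $c=8^{-r}/r$, let
$$w=W+\sum_{j=1}^rS_j+\sum_{j=2}^r(\tilde\rho_j-b)+\max\{c\eta t,\ \tilde\rho_r-b\}-\tfrac12c\eta t-b,\qquad0\le t\le1 .$$
This function is locally semiconvex, and $w(\cdot,0)\le f\circ F_\e$ for small $\e$. Its momentum is bounded independently of $\e$, and we take this bound as $K$. To see that $w$ is a subsolution, it suffices to check that almost everywhere $H\le o(\eta)$, and that $H\le-c\eta+o(\eta)$ if $\rho_r\le2\eta$.

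Suppose that $I(\theta_j)\ne e_j$ for some $j\ge2$, or $I(\theta_j')\ne e_j'$ for some $j\ge1$. Then $|\sigma|\ge1/5$ by \eqref{switch}, and $H\le-1$ if $\Lambda$ is large. We exclude this case from now on. By \eqref{select}, for $j\ge2$,
\begin{equation}\label{term}
-I(\theta_j)I(\theta_j')\,p_j\le-|e_j'|\,|y_{j-1}|\,\rho_j^{1-j}/j+o(\eta).
\end{equation}

If $e_1'=1$, then \eqref{gain} applies. When $I(\theta_1)=e_1$ it gives $H\le-\eta/5+o(\eta)$. When $I(\theta_1)\ne e_1$ we have $|\sigma|\ge A/5$, so for $\Lambda\ge100$,
$$H\le3A^2-\Lambda A^2/25+o(\eta)\le-\eta+o(\eta).$$

If $e_1'=0$, the first term of $H$ vanishes and $H\le o(\eta)$. If moreover $\rho_r\le2\eta$, take $j$ from Lemma \ref{chain}. Then $|e_j'|=1$ by \eqref{select}, and \eqref{term} gives $H\le-c\eta+o(\eta)$.

So $w$ is a subsolution. At any $x_0$ with $F(x_0)=0$, comparison gives
$$v^\e(x_0,1)-u(0,1)\ge w(x_0,1)\ge c\eta/2-o(\eta).$$
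Since $\eta=\e^{1/(3+h_r-1/n)}$, this exceeds $\e^{1/\kappa'}$ for small $\e$.
\end{proof}

\end{document}
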